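\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Mp}{\mathcal{M}^+}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp ABP and Faber-Krahn inequalities]{On the sharp Aleksandrov-Bakelman-Pucci and Faber-Krahn inequalities for the normalized $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal constant in the Aleksandrov-Bakelman-Pucci estimate for
\[
-\Delta_p^Nu\leq f,\qquad p\geq2,\quad f\in L^q,\quad q\geq p/2,
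\]
in sets of given measure. The constant is stable as $p\to\infty$. We prove that balls minimize the principal eigenvalue of $\Delta_p^N$ for every $p\geq2$, with a stability estimate independent of $p$. We also show that this Faber-Krahn inequality is false for $p<2n/(n+1)$, so that it holds in all dimensions exactly when $p\geq2$, and that it is false for Pucci's maximal operator.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with optimal $L^\infty$ bounds for the normalized $p$-Laplacian
\begin{equation}\label{op}
\Delta_p^Nu:=\frac1p\,|\nabla u|^{2-p}\,{\rm div}\big(|\nabla u|^{p-2}\nabla u\big)=\frac1p\,\Delta u+\frac{p-2}{p}\,\Delta_\infty^Nu,
\end{equation}
where $\Delta_\infty^Nu=|\nabla u|^{-2}D^2u\nabla u\cdot\nabla u$, and with the isoperimetric problem for its principal eigenvalue. The operator governs tug-of-war games with noise \cite{PS}. It is not in divergence form, and its ellipticity degenerates as $p\to\infty$.

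Charro, De Philippis, Di Castro and M\'aximo \cite{CDDM} studied how the Aleksandrov-Bakelman-Pucci (ABP) estimate for $-\Delta_p^Nu\leq f$ depends on $p$. The classical estimate, in terms of $\|f\|_{L^n}$, holds with a constant of order $p^{1-1/n}$, and they proved that it is false for $p=\infty$. They also found a substitute with bounded constants, in which $f$ is measured by its supremum on each level set of $u$. It implies
\[
\sup_\Omega u\leq\sup_{\partial\Omega}u^++\frac{2p}{p-1}\,{\rm diam}(\Omega)^2\,\|f^+\|_{L^\infty(\Omega)}.
\]
We refer to \cite{BBSSS} for recent ABP estimates for related operators.

In Theorem \ref{ABP} we obtain a family of estimates which is stable in $p$, involves an integral norm, and has the best possible constant. Let $B_R$ be a ball with the same measure as $\Omega$. For $p\geq2$ and $q\geq p/2$ we prove
\begin{equation}\label{intro.ABP}
\sup_\Omega u\leq\sup_{\partial\Omega}u^++C(n,p,q)\,R^{2-n/q}\,\|f^+\|_{L^q(\Omega)},
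\end{equation}
where $C(n,p,q)$ is the explicit constant dictated by radial solutions, whenever that constant is finite. As $p\to\infty$ it tends to $1/2$, the optimal constant for the infinity Laplacian.

\medskip

The same method applies to the principal eigenvalue $\lambda_p(\Omega)$ of $\Delta_p^N$. Kawohl, Kr\"omer and Kurtz \cite{KKK} computed it for balls. Crasta, Fragal\`a and Kawohl \cite{CFK} used the ABP method to get a non-optimal lower bound in terms of $|\Omega|$, and they discuss as an open problem the Faber-Krahn inequality
\begin{equation}\label{intro.FK}
\lambda_p(\Omega)\geq\lambda_p(B_R).
\end{equation}
To our knowledge it had not been decided for any finite $p\neq2$. There is no Rayleigh quotient for $\lambda_p(\Omega)$, so the classical proof is not available.

We prove \eqref{intro.FK} for every $p\geq2$ and every bounded open set. In fact, Theorem \ref{FK} gives
\[
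\lambda_p(\Omega)\geq\lambda_p(B_R)\big(1+c(n)\,\A(\Omega)^3\big),
\]
where $\A$ is the Fraenkel asymmetry and $c(n)>0$ does not depend on $p$. On the other hand, \eqref{intro.FK} is false for $1<p<2n/(n+1)$, see Theorem \ref{shell}. Hence it is true in all dimensions if and only if $p\geq2$.

One may ask whether invariance under rotations and uniform ellipticity are enough, at least for operators close to the Laplacian. The model case is Pucci's maximal operator, for which the Faber-Krahn question was raised by Birindelli and Leoni \cite{BL}; see also \cite{BGI}. Theorem \ref{pucci} answers it in the negative, in every dimension and for every ellipticity ratio larger than one. The ball is not even a local minimizer with respect to $\mathcal C^1$ perturbations.

\medskip

Let us comment on the proofs. As in \cite{CDDM} we work one level set at a time, but we use the isoperimetric inequality in place of the Gauss-Bonnet theorem. This is Talenti's method \cite{T1,T2}, with data averaged on level sets as in \cite{AT}. It has been applied to equations with gradient terms in \cite{FPR,HNR}, among other works. We apply it to
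\[
-{\rm div}\big(|\nabla u|^{p-2}\nabla u\big)\leq p\,|\nabla u|^{p-2}f,
\]
a form of the equation used for regularity purposes in \cite{APR}, where the exponent $p/2$ also appears. The point is that for this power of the gradient the inequality for the flux through the level sets becomes \emph{linear}. It involves the radial Laplacian in the fractional dimension $1+\frac{n-1}{p-1}$, and can be tested against Green's functions and eigenfunctions. The choice of level in the stability estimate follows Hansen and Nadirashvili \cite{HN}. The example for Pucci's operator uses the fact, familiar from Wolff's work \cite{W}, that a nonlinear equation need not replace oscillating boundary values by their mean.

Some questions remain. We do not decide \eqref{intro.FK} for $2n/(n+1)\leq p<2$, and we do not find the best constant in \eqref{intro.ABP} for $q<p/2$. Since our $q$ grows with $p$, we say nothing on the question in \cite{CDDM} about $\Delta_\infty^N$ with a fixed finite $q$. The power $3$ of the asymmetry is presumably not optimal; for $p=2$ the optimal power is $2$, see \cite{BDV}.

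Section \ref{sec.prelim} fixes the notation. The ABP estimate is proved in Section \ref{sec.ABP} and the Faber-Krahn inequality in Section \ref{sec.FK}. In Section \ref{sec.limit} we let $p\to\infty$, and Section \ref{sec.examples} contains the counterexamples. An approximation lemma is postponed to the Appendix.

\section{Notation and preliminaries}\label{sec.prelim}

Throughout, $n\geq2$, $\Omega\subset\R^n$ is bounded, open and nonempty, $B_r$ is the ball of radius $r$ centered at the origin, and $\omega_n=|B_1|$. Unless we say otherwise, $R$ is defined by $|B_R|=|\Omega|$. Functions of $r$ are identified with radial functions. We write $q'=q/(q-1)$ and
\[
\alpha=\alpha_p=\frac{n-1}{p-1}.
\]

Equations are understood in the viscosity sense, with the semicontinuous envelopes of the operator at points where the gradient of the test function vanishes; see \cite[Section 9]{CIL} and \cite[Section 2]{CDDM}. In particular, a $\mathcal C^2$ function is a viscosity solution if it solves the equation classically on a dense set where its gradient is not zero.

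For a radial function $\psi$ we have
\begin{equation}\label{radial}
\Delta_p^N\psi=\frac1{p'}\,r^{-\alpha}(r^\alpha\psi')'\qquad\text{where }\psi'\neq0.
\end{equation}
Thus, if $f\in\mathcal C(\overline B_R)$ is radial and positive, a solution of $-\Delta_p^N\psi=f$ vanishing on $\partial B_R$ is given by
\[
\psi(r)=p'\int_r^R\sigma^{-\alpha}\int_0^\sigma s^\alpha f(s)\,ds\,d\sigma .
\]
By Fubini's theorem,
\begin{equation}\label{green}
\psi(0)=\int_{B_R}G_Rf\,dx,\qquad G_R(r):=\frac{p'}{n\omega_n}\,r^{\alpha+1-n}\int_r^R\sigma^{-\alpha}\,d\sigma.
\end{equation}
Near the origin $G_R$ behaves like $r^{\alpha+1-n}$, $r^{2-n}|\log r|$ or $r^{2-n}$, according as $\alpha<1$, $\alpha=1$ or $\alpha>1$. Therefore
\[
G_R\in L^{q'}(B_R)\quad\text{if and only if}\quad q>q_*:=\frac{n}{\min\{2,1+\alpha\}}.
\]
Note that $q_*<n$. We set
\begin{equation}\label{const}
C(n,p,q):=\|G_1\|_{L^{q'}(B_1)},
\end{equation}
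so that $\|G_R\|_{L^{q'}(B_R)}=C(n,p,q)R^{2-n/q}$. For instance, $C(n,p,\infty)=\frac{p}{2(n+p-2)}$.

\begin{definition}\label{def.eig}
The principal eigenvalue $\lambda_p(\Omega)$ is the infimum of the numbers $\lambda>0$ for which some $u\in\mathcal C(\overline\Omega)$ satisfies
\begin{equation}\label{subeig}
-\Delta_p^Nu\leq\lambda u^+\ \text{ in }\Omega,\qquad u\leq0\ \text{ on }\partial\Omega,\qquad\sup_\Omega u>0.
\end{equation}
\end{definition}

In smooth domains this is the usual eigenvalue with a positive eigenfunction, see \cite{BD,CFK}.

Let $j$ be the first positive zero of the Bessel function $J_\nu$, $\nu=(\alpha-1)/2$, and put $\lambda_B=j^2/p'$. Let $\varphi$ be the multiple of $r^{-\nu}J_\nu(jr)$ with $\varphi(0)=1$. It is a smooth radial function, positive and decreasing in $[0,1)$, and
\begin{equation}\label{bessel}
-(r^\alpha\varphi')'=p'\lambda_B\,r^\alpha\varphi,\qquad\varphi(1)=0.
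\end{equation}
Both $j$ and $\varphi$ depend continuously on $\alpha\in[0,\infty)$. We have
\begin{equation}\label{ball}
\lambda_p(B_R)=\lambda_BR^{-2},
\end{equation}
as in \cite{KKK}. Indeed, we may take $R=1$, and then $\varphi$ is admissible in \eqref{subeig}. Conversely, if $u$ satisfies \eqref{subeig} in $B_1$ and $\rho>1$, a positive multiple of $\varphi(\cdot/\rho)$ touches $u$ from above at an interior point. This gives $\lambda\geq\lambda_B\rho^{-2}$.

The Fraenkel asymmetry of a set $E$ of finite positive measure is
\[
\A(E)=\inf\big\{|E\triangle B|/|E|:\ B\text{ is a ball and }|B|=|E|\big\}\in[0,2).
\]
For a continuous function $v\geq0$ with compact support we define $r_v(t)$, the decreasing rearrangement $v^*$, and the isoperimetric ratio $\Theta_v(t)$ by
\[
|\{v>t\}|=\omega_nr_v(t)^n,\qquad v^*(r)=\inf\{t\geq0:\ r_v(t)\leq r\},
\]
\[
\Theta_v(t)=\frac{P(\{v>t\})}{n\omega_nr_v(t)^{n-1}}\qquad(0\leq t<\max v),
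\]
where $P$ is the perimeter. Recall that $\|u^*-v^*\|_\infty\leq\|u-v\|_\infty$. The quantitative isoperimetric inequality \cite{FMP} states that
\begin{equation}\label{iso}
\Theta_v(t)\geq1+c(n)\,\A(\{v>t\})^2.
\end{equation}

\section{The sharp ABP estimate for the normalized $p$-Laplacian}\label{sec.ABP}

\begin{theorem}\label{ABP}
Let $2\leq p<\infty$, $p/2\leq q\leq\infty$ and $q>q_*$. Let $f\in\mathcal C(\Omega)$, and suppose that $u\in\mathcal C(\overline\Omega)$ is a viscosity solution of $-\Delta_p^Nu\leq f$ in $\Omega$. Then
\begin{equation}\label{ABP.est}
\sup_\Omega u\leq\sup_{\partial\Omega}u^++C(n,p,q)\,R^{2-n/q}\,\|f^+\|_{L^q(\Omega)},
\end{equation}
with $C(n,p,q)$ given by \eqref{const}. If $\Omega$ is a ball the constant cannot be lowered, and for $1\leq q\leq q_*$ the estimate holds with no finite constant.
\end{theorem}

Applying the theorem to $-u$ gives the corresponding bound for supersolutions.

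We first work with smooth functions. We call $(U,v)$ a \emph{regular pair} if $U$ is bounded, open and nonempty, $v$ is smooth near $\overline U$, $v>0$ in $U$, $v=0$ on $\partial U$, and $v$ has finitely many critical points in $\overline U$. Level sets and rearrangements refer to the function equal to $v$ in $U$ and to $0$ elsewhere.

Let $|U|=|B_\rho|$ and $w=v^*$. The function $t\mapsto|\{v>t\}|$ is continuous and strictly decreasing on $[0,\max v]$. Near each regular value it is $\mathcal C^1$, with derivative $-\int_{\{v=t\}}|\nabla v|^{-1}d\Hn$. Hence $w$ is continuous on $[0,\rho]$ and $\mathcal C^1$ outside a finite set, where $w'<0$. In particular it is absolutely continuous. If $t=w(r)$ is a regular value, we define the probability average
\begin{equation}\label{average}
\av{F}(r)=\frac{|w'(r)|}{n\omega_nr^{n-1}}\int_{\{v=t\}}\frac{F}{|\nabla v|}\,d\Hn.
\end{equation}
The coarea formula reads
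\begin{equation}\label{coarea}
\int_{\{v>w(r)\}}F\,dx=n\omega_n\int_0^r\av{F}(s)\,s^{n-1}\,ds.
\end{equation}
For $h\geq0$ we put $\tilde h=\av{h^{p/2}}^{2/p}$. By Jensen's inequality and \eqref{coarea},
\begin{equation}\label{contraction}
\|\tilde h\|_{L^q(B_\rho)}\leq\|h\|_{L^q(U)}\qquad\text{for }q\geq p/2.
\end{equation}

The next lemma is the core of the paper.

\begin{lemma}\label{core}
Let $2\leq p<\infty$ and let $(U,v)$ be a regular pair. Let $h\geq0$ be bounded, and suppose that, away from the critical points of $v$, $h$ is continuous and $-\Delta_p^Nv\leq h$. Then, for all but finitely many $r\in(0,\rho)$,
\begin{equation}\label{core.est}
\Theta_v(w(r))\,|w'(r)|\leq\av{|\nabla v|^p}^{1/p}(r)\leq p'\,r^{-\alpha}\int_0^rs^\alpha\,\tilde h(s)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
\textsc{Step 1.} Let $t=w(r)$ be a regular value. Taking $F=|\nabla v|$ in \eqref{average} and using the isoperimetric inequality, we get
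\begin{equation}\label{first}
|w'|\leq\Theta_v(t)\,|w'|=\av{|\nabla v|}\leq\av{|\nabla v|^p}^{1/p}.
\end{equation}
This contains the first inequality in \eqref{core.est}. Define $\gamma(r)>0$ by
\[
n\omega_n\,r^{n-1}\gamma(r)^{p-1}=\int_{\{v=t\}}|\nabla v|^{p-1}\,d\Hn.
\]
Taking $F=|\nabla v|^p$ in \eqref{average} gives $\av{|\nabla v|^p}=\gamma^{p-1}|w'|$. Together with \eqref{first}, this yields
\begin{equation}\label{second}
\av{|\nabla v|^p}^{1/p}\leq\gamma.
\end{equation}

\medskip

\noindent\textsc{Step 2.} Let $J(r)=r^{n-1}\gamma(r)^{p-1}$. The field $|\nabla v|^{p-2}\nabla v$ is $\mathcal C^1$, because $p\geq2$. The divergence theorem in $\{v>t\}$ and \eqref{coarea} give
\[
J(r)=-p\int_0^r\av{|\nabla v|^{p-2}\Delta_p^Nv}(s)\,s^{n-1}\,ds.
\]
The integrand is bounded. So $J$ extends continuously to $[0,\rho]$, with $J(0)=0$, and outside a finite set it is positive and $\mathcal C^1$. Since $p\geq2$, we can apply H\"older's inequality with exponents $p/2$ and $p/(p-2)$, and then \eqref{second}:
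\[
J'\leq p\,r^{n-1}\av{h\,|\nabla v|^{p-2}}\leq p\,r^{n-1}\,\tilde h\,\av{|\nabla v|^p}^{\frac{p-2}{p}}\leq p\,r^{n-1}\,\tilde h\,\gamma^{p-2}.
\]
Now $J^{1/(p-1)}=r^\alpha\gamma$ and $n-1=\alpha(p-1)$. Therefore
\[
(r^\alpha\gamma)'=\frac{J'}{(p-1)(r^\alpha\gamma)^{p-2}}\leq p'\,r^\alpha\,\tilde h.
\]
The unknown $\gamma$ has disappeared from the right-hand side. Integrating from $0$ and using \eqref{second} once more, we obtain \eqref{core.est}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ABP}]
After subtracting $\sup_{\partial\Omega}u^+$, we may assume that $u\leq0$ on $\partial\Omega$ and $\sup_\Omega u>0$. It suffices to treat $q<\infty$, since the case $q=\infty$ follows by letting $q\to\infty$.

Lemma \ref{approx} provides regular pairs $(U_k,v_k)$, with $U_k\subset\Omega$, such that $v_k\to u^+$ uniformly and
\[
-\Delta_p^Nv_k\leq h_k:=f^++e_k,\qquad\|e_k\|_{L^q(U_k)}\to0.
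\]
Let $|U_k|=|B_{\rho_k}|$, so that $\rho_k\leq R$ and $G_{\rho_k}\leq G_R$. We integrate \eqref{core.est} over $(0,\rho_k)$, using $\Theta_{v_k}\geq1$. By \eqref{green} and \eqref{contraction},
\[
\max v_k\leq\int_{B_{\rho_k}}G_{\rho_k}\tilde h_k\,dx\leq\|G_R\|_{L^{q'}(B_R)}\,\|h_k\|_{L^q(U_k)}.
\]
Letting $k\to\infty$ proves \eqref{ABP.est}.

If $\Omega=B_R$, the radial solutions in \eqref{green} have $\sup\psi=\int G_Rf$. The supremum of this integral over positive, continuous, radial $f$ with $\|f\|_{L^q}=1$ is $\|G_R\|_{L^{q'}}$, whether finite or not. This proves the last two assertions.
\end{proof}

\begin{remark}
Integrating \eqref{core.est} over $(r,\rho_k)$ instead gives a pointwise comparison. If $-\Delta_p^Nu\leq1$ in $\Omega$ and $u\leq0$ on $\partial\Omega$, then
\[
(u^+)^*(r)\leq\frac{p}{2(n+p-2)}\,(R^2-r^2),\qquad0\leq r\leq R,
\]
and the right-hand side is the solution in the ball.
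\end{remark}

\section{A stable Faber-Krahn inequality}\label{sec.FK}

\begin{theorem}\label{FK}
There is a constant $c(n)>0$ such that, for every $2\leq p<\infty$ and every bounded open set $\Omega\subset\R^n$,
\[
\lambda_p(\Omega)\geq\lambda_p(B_R)\big(1+c(n)\,\A(\Omega)^3\big),\qquad|B_R|=|\Omega|.
\]
In particular, balls minimize $\lambda_p$ among sets of given measure, and every minimizer coincides with a ball up to a null set.
\end{theorem}

We need a version of Lemma \ref{core} for viscosity subsolutions which keeps track of the isoperimetric ratio.

\begin{lemma}\label{weak}
Let $2\leq p<\infty$ and $\lambda,\beta\geq0$. Suppose that $u\in\mathcal C(\overline\Omega)$ satisfies
\[
-\Delta_p^Nu\leq\lambda u^++\beta\ \text{ in }\Omega,\qquad u\leq0\ \text{ on }\partial\Omega,\qquad M:=\sup_\Omega u>0.
\]
Extend $u^+$ by zero, and write $w=(u^+)^*$, $r(t)=r_{u^+}(t)$ and $\Theta=\Theta_{u^+}$. Let $\rho\geq r(0)$. Then every continuous $m:[0,\rho]\to[0,\infty)$ satisfies
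\begin{equation}\label{weak.est}
\int_0^M\Theta(t)\,m(r(t))\,dt\leq p'\int_0^\rho m(r)\,r^{-\alpha}\int_0^rs^\alpha\big(\lambda w(s)+\beta\big)\,ds\,dr.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{approx} with $f=\lambda u^++\beta$ and $q=n+p$, and note that $q>\max\{p/2,q_*\}$. The resulting pairs satisfy $|U_k|\leq|B_\rho|$. Lemma \ref{core} applies with
\[
h_k=\lambda v_k+\beta+\lambda\|u^+-v_k\|_\infty+e_k.
\]
Since $v_k$ is constant on its level sets and $p/2\geq1$, Minkowski's inequality gives
\[
\tilde h_k\leq\lambda v_k^*+\beta+\lambda\|u^+-v_k\|_\infty+\tilde e_k .
\]

We multiply \eqref{core.est} by $m(r)$, integrate, and substitute $t=v_k^*(r)$ on the left-hand side, which becomes
\[
\int_0^{\max v_k}\Theta_{v_k}(t)\,m(r_{v_k}(t))\,dt.
\]
For all but countably many $t\in(0,M)$ we have $|\{u=t\}|=0$, and then $\{v_k>t\}\to\{u>t\}$ in measure. By the lower semicontinuity of the perimeter and Fatou's lemma, the lower limit of these integrals is at least the left-hand side of \eqref{weak.est}.

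On the right-hand side, $v_k^*\to w$ uniformly. By \eqref{green} and \eqref{contraction}, the contribution of $\tilde e_k$ is at most
\[
\|m\|_\infty\,\|G_\rho\|_{L^{q'}(B_\rho)}\,\|e_k\|_{L^q(U_k)},
\]
which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FK}]
By scaling we take $R=1$. Let $\lambda$ and $u$ satisfy \eqref{subeig}, with $\sup u=1$, and set
\[
\delta=\lambda/\lambda_B-1,\qquad\A=\A(\Omega).
\]
By \eqref{ball}, we have to show that $\delta\geq c\A^3$. We use the notation of Lemma \ref{weak}. As $p\geq2$, the parameter $\alpha$ stays in the compact interval $[0,n-1]$. For this reason all the positive constants $c$, $C$ below depend only on $n$.

\medskip

\noindent\textsc{Step 1.} We apply \eqref{weak.est} with $\rho=1$, $\beta=0$ and
\[
m(r)=-r^\alpha\varphi'(r)=p'\lambda_B\int_0^rs^\alpha\varphi(s)\,ds.
\]
This function is increasing and $m(0)=0$. By Fubini's theorem and $\varphi(1)=0$, the right-hand side of \eqref{weak.est} equals
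\[
p'\lambda\int_0^1s^\alpha\varphi\,w\,ds=(1+\delta)\int_0^1w\,m'\,ds=(1+\delta)\int_0^1m(r(t))\,dt.
\]
Hence
\begin{equation}\label{deficit}
\int_0^1\big(\Theta(t)-1\big)\,m(r(t))\,dt\leq\delta\int_0^1m(r(t))\,dt.
\end{equation}
The last integral is positive and $\Theta\geq1$, so $\delta\geq0$. This is already the Faber-Krahn inequality. From now on we may assume that $\delta\leq1$ and $\A>0$.

\medskip

\noindent\textsc{Step 2.} We check that $u$ is not concentrated on a small set. Choose $K=K(n)\geq4$ with $p'\lambda\leq2j^2\leq K$. With $m\equiv1$, \eqref{weak.est} gives
\[
1\leq p'\lambda\int_0^1\int_0^r\Big(\frac sr\Big)^\alpha w(s)\,ds\,dr\leq K\int_0^1w\,ds.
\]
Let $r_1=1/(2K)$. Since $w\leq1$ is nonincreasing, $\int_0^1w\leq r_1+w(r_1)$. Therefore
\begin{equation}\label{bulk}
w\geq r_1\qquad\text{on }[0,r_1].
\end{equation}

\medskip

\noindent\textsc{Step 3.} Let
\[
\theta=\A/8,\qquad\rho=(1-\theta)^{1/n}>1/2,\qquad t_0=w(\rho).
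\]
Then $r(t_0)\leq\rho$, and $r(t)>\rho$ for $0\leq t<t_0$. For such $t$ the set $E=\{u>t\}$ satisfies $|\Omega\setminus E|\leq\theta|\Omega|$. Let $B'$ be any ball with $|B'|=|E|$, and let $B$ be the concentric ball with $|B|=|\Omega|$. Then
\[
\A\,|\Omega|\leq|\Omega\triangle B|\leq|E\triangle B'|+2\theta|\Omega|,
\]
so $\A(E)\geq3\A/4$. Moreover, the weight of Step 1 satisfies $c\leq m(r(t))\leq C$ for these $t$, and $m\leq C$ everywhere. Thus \eqref{iso} and \eqref{deficit} give
\begin{equation}\label{t0.upper}
\A^2\,t_0\leq C\delta.
\end{equation}
If $t_0\geq r_1/2$ we are done, because $\A<2$.

\medskip

\noindent\textsc{Step 4.} Suppose that $t_0<r_1/2$. The function $u-t_0$ satisfies the hypotheses of Lemma \ref{weak} with $\beta=\lambda t_0$ and with the radius $\rho$ of Step 3. We use the weight $-r^\alpha\frac{d}{dr}\varphi(r/\rho)$ and the bound $\Theta\geq1$. Computing as in Step 1, we find
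\[
\lambda_B\rho^{-2}Q\leq\lambda Q+\lambda t_0\int_0^\rho s^\alpha\varphi(s/\rho)\,ds,
\]
where
\[
Q=\int_0^\rho s^\alpha\varphi(s/\rho)\,(w-t_0)^+\,ds .
\]
By \eqref{bulk}, $Q\geq\frac{r_1}2\int_0^{r_1}s^\alpha\varphi(2s)\,ds\geq c$. It follows that
\[
\frac{2\theta}{n}\leq\rho^{-2}-1\leq\delta+Ct_0.
\]
Multiplying by $\A^2$ and using \eqref{t0.upper}, we conclude that $\A^3\leq C\delta$.
\end{proof}

\section{The limit as $p\to\infty$}\label{sec.limit}

The eigenvalue $\lambda_B$ tends to $\pi^2/4$, the eigenvalue of $\Delta_\infty^N$ in the unit ball \cite{Ju}. Theorem \ref{ABP} also has a limit, and it is the optimal estimate for the infinity Laplacian.

\begin{proposition}
As $p\to\infty$, we have $C(n,p,q)\to1/2$, uniformly in $q\geq p/2$. Moreover, if $f\in\mathcal C(\Omega)$ and $u\in\mathcal C(\overline\Omega)$ satisfies $-\Delta_\infty^Nu\leq f$ in $\Omega$, then
\[
\sup_\Omega u\leq\sup_{\partial\Omega}u^++\tfrac12\,R^2\,\|f^+\|_{L^\infty(\Omega)},
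\]
with equality for $u=(R^2-|x|^2)/2$ and $f=1$ in $B_R$.
\end{proposition}

\begin{proof}
For $p\geq4n$ we have $G_1\leq C(n)r^{1-n}$ and $q'\leq2n/(2n-1)<n/(n-1)$. As $p\to\infty$, $q'\to1$ and $G_1\to(1-r)r^{1-n}/(n\omega_n)$, whose integral over $B_1$ is $1/2$. The first claim follows by dominated convergence.

For the second one, assume $u\leq0$ on $\partial\Omega$ and let $D=\{u>\eta\}$, with $0<\eta<\sup u$. For small $\varepsilon$, the sup-convolution \eqref{supconv} satisfies $-\Delta_\infty^Nu^\varepsilon\leq\|f^+\|_\infty$ in $D$. Any test function touching it from above has Hessian at least $-\varepsilon^{-1}I$. Hence
\[
-\Delta_p^Nu^\varepsilon\leq\|f^+\|_\infty+\frac n{p\varepsilon}\qquad\text{in }D.
\]
We apply Theorem \ref{ABP} in $D$ with $q=\infty$, and let $p\to\infty$, $\varepsilon\to0$ and $\eta\to0$, in this order.
\end{proof}

In \cite{CDDM}, compactness as $p\to\infty$ is obtained from barriers, which require a bounded right-hand side. For zero boundary values, Lemma \ref{core} gives a stable gradient bound under an integral assumption.

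\begin{proposition}\label{gradient}
Let $4n\leq p<\infty$ and $f\in\mathcal C(\Omega)\cap L^{p/2}(\Omega)$. If $u\in\mathcal C(\overline\Omega)$ solves $-\Delta_p^Nu=f$ in $\Omega$ and vanishes on $\partial\Omega$, then $u\in W_0^{1,p}(\Omega)$ and
\[
\Big(\frac1{|\Omega|}\int_\Omega|\nabla u|^p\Big)^{1/p}\leq C(n)\,R\,\Big(\frac1{|\Omega|}\int_\Omega|f|^{p/2}\Big)^{2/p}.
\]
\end{proposition}

\begin{proof}
By scaling let $R=1$, and put $q=p/2\geq2n$. Take $v_k$ and $h_k$ as in the proof of Theorem \ref{ABP}. By \eqref{core.est}, H\"older's inequality and \eqref{contraction},
\[
\av{|\nabla v_k|^p}^{1/p}\leq2\int_0^{\rho_k}\tilde h_k\,ds\leq C(n)\,\|h_k\|_{L^q(U_k)}.
\]
By \eqref{coarea}, this bounds $v_k$ in $W^{1,p}_0(\Omega)$. Letting $k\to\infty$ gives the estimate for $u^+$, and the same argument applies to $u^-$.
\end{proof}

By Morrey's inequality, solutions $u_p$ with zero boundary values are therefore equicontinuous as $p\to\infty$, provided that the norms $\|f_p\|_{L^{p/2}(\Omega)}$ of their right-hand sides are bounded.

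\section{Examples}\label{sec.examples}

The proof of Lemma \ref{core} uses $p\geq2$ in H\"older's inequality. Our first example shows that the restriction is not an artifact of the method.

\begin{theorem}\label{shell}
Let $1<p<2n/(n+1)$. For small $\varepsilon>0$ the shell $S_\varepsilon=B_1\setminus\overline B_\varepsilon$ satisfies
\[
\lambda_p(S_\varepsilon)\,|S_\varepsilon|^{2/n}<\lambda_p(B_1)\,|B_1|^{2/n}.
\]
Consequently, for each $p\in(1,2)$ the Faber-Krahn inequality fails in every dimension $n>p/(2-p)$.
\end{theorem}

\begin{proof}
Let $\lambda^\varepsilon$ be the first Dirichlet eigenvalue of $-(r^\alpha\psi')'=p'\lambda r^\alpha\psi$ in $(\varepsilon,1)$, and let $\psi>0$ be the eigenfunction. Since $r^\alpha\psi'$ is strictly decreasing, $\psi'$ vanishes at one radius only. By \eqref{radial}, $\psi$ is a viscosity solution of $-\Delta_p^N\psi=\lambda^\varepsilon\psi$ in $S_\varepsilon$. Hence $\lambda_p(S_\varepsilon)\leq\lambda^\varepsilon$.

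Let $\eta$ vanish in $[0,\varepsilon]$, equal $1$ in $[2\varepsilon,1]$, and be affine in between. We use $\varphi\eta$ in the Rayleigh quotient of the one-dimensional problem. Integrating by parts with the help of \eqref{bessel}, we get
\[
p'\lambda^\varepsilon\leq\frac{\int|(\varphi\eta)'|^2r^\alpha}{\int\varphi^2\eta^2r^\alpha}=p'\lambda_B+\frac{\int\varphi^2|\eta'|^2r^\alpha}{\int\varphi^2\eta^2r^\alpha}\leq p'\lambda_B+C\varepsilon^{\alpha-1}.
\]
On the other hand, $|S_\varepsilon|=|B_1|(1-\varepsilon^n)$. The condition $p<2n/(n+1)$ means that $\alpha-1>n$, so the gain in measure outweighs the increase of the eigenvalue.
\end{proof}

The second example concerns Pucci's maximal operator
\[
\Mp(X)=\sup\{{\rm trace}(aX):\ I\leq a\leq\Lambda I\},\qquad\Lambda>1.
\]
Let $\mu(\Omega)$ be defined as in Definition \ref{def.eig}, with $\Mp(D^2u)$ in place of $\Delta_p^Nu$. In smooth domains it is the eigenvalue of $\Mp$ with a positive eigenfunction, see \cite{BEQ,BD}.

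\begin{theorem}\label{pucci}
For every $n\geq2$ and $\Lambda>1$ there are smooth domains $\Omega_k$, converging to $B_1$ in $\mathcal C^1$, such that
\[
|\Omega_k|<|B_1|\qquad\text{and}\qquad\mu(\Omega_k)\leq\mu(B_1).
\]
\end{theorem}

\begin{proof}
\textsc{Step 1.} Let $\mu=\mu(B_1)$, and let $\phi\in\mathcal C^2(\overline B_1)$ be the positive radial solution of
\begin{equation}\label{pucci.eq}
\Mp(D^2\phi)+\mu\phi=0
\end{equation}
with $\phi(1)=0$, see \cite{BEQ}. By Hopf's lemma we can normalize it by $\phi'(1)=-1$. The equation at $r=1$ then forces $\phi''(1)>0$. So near $r=1$ we have $\phi''>0>\phi'$, and \eqref{pucci.eq} is the linear equation $\Lambda\phi''+(n-1)\phi'/r+\mu\phi=0$. It follows that $\phi$ is smooth near $\partial B_1$ and extends as a solution of \eqref{pucci.eq} to a larger ball.

For $\xi\in\R^n$ and $\tau,b\in\R$, consider the matrix
\[
Y=\cos\tau\,(\xi\otimes\xi-e_1\otimes e_1)-\sin\tau\,(\xi\otimes e_1+e_1\otimes\xi)-b\,\xi\otimes\xi.
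\]
If $\xi=e_n$ and $b=0$, its nonzero eigenvalues are $\pm1$, so $\Mp(Y)=\Lambda-1>0$. We can therefore fix $b>0$ and a small ball $V$ centered at $e_n$ so that
\begin{equation}\label{Y}
\Mp(Y)\geq0\qquad\text{for all }\tau\in\R\text{ and }\xi=x/|x|^2,\ x\in V.
\end{equation}
Fix also $\chi\in\mathcal C_c^\infty(V)$ with $\chi\geq0$ and $\chi(e_n)>0$.

\medskip

\noindent\textsc{Step 2.} For large integers $k$ we work in $B_{1+1/k}$, where $|x|^k\leq3$. Constants do not depend on $k$. Let
\[
\psi(x)=k^{-3/2}\,\chi(x)\,|x|^k\,(\cos kx_1-b).
\]
Then $D^2\psi=k^{1/2}|x|^k\big(\chi Y+O(1/k)\big)$, with $\xi=x/|x|^2$ and $\tau=kx_1$. We bound
\[
E:=\Mp(D^2\phi+D^2\psi)+\mu(\phi+\psi)
\]
from below in two ways. By \eqref{Y}, $\Mp(D^2\psi)\geq-C$, and since $\phi$ is $\mathcal C^2$ this gives $E\geq-C$. By \eqref{pucci.eq}, we also have $E\geq-Ck^{1/2}|x|^k$. Taking the geometric mean of the two bounds,
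\[
E\geq-Ck^{1/4}|x|^{k/2}.
\]
The function $\zeta=Kk^{-7/4}|x|^{k/2}$, with $K>0$, is convex and nonnegative, and $\Delta\zeta\geq\frac K{16}k^{1/4}|x|^{k/2}$. Moreover $\Mp(X+Z)\geq\Mp(X)+{\rm trace}\,Z$ when $Z\geq0$. Hence, if $K$ is a large constant, $v=\phi+\psi+\zeta$ satisfies
\begin{equation}\label{pucci.sub}
-\Mp(D^2v)\leq\mu v\qquad\text{in }B_{1+1/k}.
\end{equation}

\medskip

\noindent\textsc{Step 3.} We have
\[
|\psi|\leq Ck^{-3/2},\qquad\zeta\leq Ck^{-7/4},\qquad|\nabla\psi|+|\nabla\zeta|\leq Ck^{-1/2}.
\]
So, for large $k$, $v>0$ in $\overline B_{1-1/k}$, $v<0$ on $\partial B_{1+1/k}$, and $\partial_rv\leq-1/2$ in between. Thus
\[
\Omega_k:=\{v>0\}\cap B_{1+1/k}=\{r\sigma:\ \sigma\in\partial B_1,\ 0\leq r<1+d_k(\sigma)\},
\]
where $d_k$ is smooth, $d_k=O(k^{-3/2})$, and $d_k\to0$ in $\mathcal C^1$. By \eqref{pucci.sub}, $\mu(\Omega_k)\leq\mu$. Expanding the equation $v((1+d_k)\sigma)=0$, we find
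\[
d_k(\sigma)=k^{-3/2}\,\chi(\sigma)\,(\cos k\sigma_1-b)+O(k^{-7/4}).
\]
By the Riemann-Lebesgue lemma, $\int_{\partial B_1}\chi\cos k\sigma_1\,d\Hn\to0$. Therefore
\[
|\Omega_k|-|B_1|=k^{-3/2}\Big(-b\int_{\partial B_1}\chi\,d\Hn+o(1)\Big),
\]
which is negative for large $k$.
\end{proof}

\appendix

\section{}

We prove here the approximation result used in Sections \ref{sec.ABP}--\ref{sec.limit}. A similar passage from viscosity to integral inequalities is used in \cite{JJ}.

\begin{lemma}\label{approx}
Let $1<p<\infty$, $1\leq q<\infty$ and $f\in\mathcal C(\Omega)$. Suppose that $u\in\mathcal C(\overline\Omega)$ satisfies $-\Delta_p^Nu\leq f$ in $\Omega$, $u\leq0$ on $\partial\Omega$, and $\sup_\Omega u>0$. Then there are regular pairs $(U_k,v_k)$, with $\overline U_k\subset\Omega\cap\{u>0\}$, such that the functions $v_k$, extended by zero outside $U_k$, converge uniformly to $u^+$, and
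\[
e_k:=\big(-\Delta_p^Nv_k-f^+\big)^+\qquad\text{satisfies}\qquad\|e_k\|_{L^q(U_k)}\to0.
\]
\end{lemma}

\begin{proof}
Let $0<4\eta<\sup u$. The open set $D=\{u>\eta\}$ has compact closure in $\Omega$. The sup-convolution
\begin{equation}\label{supconv}
u^\varepsilon(x)=\sup_{y\in\overline\Omega}\Big\{u(y)-\frac{|x-y|^2}{2\varepsilon}\Big\}
\end{equation}
is semiconvex in $\R^n$, with $D^2u^\varepsilon\geq-\varepsilon^{-1}I$. As in \cite[Chapter 5]{CC}, we can fix $\varepsilon$ so small that $0\leq u^\varepsilon-u\leq\eta$ in $\overline D$ and
\begin{equation}\label{eps.eq}
-\Delta_p^Nu^\varepsilon\leq f^++\eta\qquad\text{in }D
\end{equation}
in the viscosity sense.

Let $z_\sigma$ be the standard mollification of $u^\varepsilon$ at scale $\sigma$. By Sard's theorem there is a regular value $b_\sigma$ of $\nabla z_\sigma$ with $|b_\sigma|\leq\sigma$. The function
\[
v_\sigma(x)=z_\sigma(x)-b_\sigma\cdot x-3\eta
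\]
has only nondegenerate critical points, and so finitely many in $\overline D$. For small $\sigma$,
\[
u-4\eta<v_\sigma<u-\eta\qquad\text{in }\overline D.
\]
In particular $v_\sigma<0$ on $\partial D$. Hence $U=D\cap\{v_\sigma>0\}$ and $v_\sigma$ form a regular pair with $\overline U\subset D$, and the extension of $v_\sigma$ by zero differs from $u^+$ by at most $4\eta$.

By Aleksandrov's theorem, at almost every point $u^\varepsilon$ has a second order Taylor expansion and $\nabla u^\varepsilon$ has the corresponding first order expansion, see \cite{EG}. At such points $\nabla v_\sigma\to\nabla u^\varepsilon$ and $D^2v_\sigma\to D^2u^\varepsilon$ as $\sigma\to0$. If $\nabla u^\varepsilon\neq0$, then \eqref{eps.eq} holds pointwise, see \cite[Appendix A]{CDDM}, and
\[
-\Delta_p^Nv_\sigma\to-\Delta_p^Nu^\varepsilon\leq f^++\eta.
\]
If instead the point is a density point of $\{\nabla u^\varepsilon=0\}$, then $D^2u^\varepsilon=0$ there, and $D^2v_\sigma\to0$. Finally, $D^2v_\sigma\geq-\varepsilon^{-1}I$ gives $-\Delta_p^Nv_\sigma\leq C(n,p)/\varepsilon$. By dominated convergence,
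\[
\big(-\Delta_p^Nv_\sigma-f^+-\eta\big)^+\to0\qquad\text{in }L^q(D).
\]
It remains to take a sequence $\eta_k\to0$ and, for each $k$, a sufficiently small $\sigma$.
\end{proof}

\end{document}
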